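\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\F{\mathbb F}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\HH{\mathrm H}
\def\cL{\mathcal L}
\def\cK{\mathcal K}
\def\cP{\mathcal P}
\def\ee{\varepsilon}
\DeclareMathOperator{\disc}{disc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Van der Waerden's Conjecture for Arbitrary Coefficient Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Van der Waerden conjectured, and Bhargava proved, that a monic polynomial of degree $d\ge3$ with independent uniform coefficients in $[-N,N]$ has Galois group $S_d$ with probability $1-O(1/N)$. We show that for $d\ge 10^6$ the intervals can be replaced by arbitrary sets of $N$ integers of size polynomial in $N$. The irreducible exceptions have probability $O(N^{-K})$, where $K\to\infty$ with $d$. In every degree $d\ge2$, we bound the probability of an exception by $O(N^{-1/2+\ee}\log H)$ for arbitrary sets of $N$ integers in $[-H,H]$.
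\end{abstract}

\section{Introduction}

Irreducibility and Galois groups of random integral polynomials
\[
f(x)=x^d+a_{d-1}x^{d-1}+\dots+a_1x+a_0
\]
are usually studied in one of two regimes. In the bounded height model the coefficient distribution is fixed and the degree grows; see \cite{BV,BKK}. In the bounded degree model $d$ is fixed and the coefficients are spread over more and more values. Most of what is known about the Galois group $G_f$ in the second model concerns coefficients that are uniform in an interval. This paper treats general independent coefficients. Throughout, ``$G_f=S_d$'' means that $f$ is separable and that its Galois group over $\Q$ is the full symmetric group.

\subsection{Background}

Suppose first that the $a_i$ are independent and uniform in $[-H,H]$, and that $d\ge3$. Van der Waerden \cite{vdW} conjectured that $\P(G_f\ne S_d)=O(1/H)$, and also that irreducible exceptions are much rarer than reducible ones. The second assertion is called the strong form of the conjecture. Gallagher \cite{Ga73} obtained the bound $O(H^{-1/2}\log H)$. The bound $O(1/H)$ is due to Chow and Dietmann \cite{CD} for $d\le4$ and to Bhargava \cite{Bh} in general. Cohen \cite{Co} and O'Dorney \cite{OD} allow some of the coefficients to be prescribed.

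The strong form was settled very recently. Anderson, Chow, Dietmann, Hokken, Koymans, Lemke Oliver, Sawin and Shusterman \cite{ACD} bounded the probability of an irreducible exception by $O(H^{-1-\delta})$ for $d\ge40$, where $\delta=1/440$, and $\delta$ can be taken close to $1/14$ for large $d$. Ben-Porath \cite{BP}, who also describes related work of Entin, then obtained $O(H^{1-\lfloor d/2\rfloor})$ for $d\ge6$. His argument rests on the uniform Bombieri--Lang theorem announced by Alp\"oge et al., whose proof is at present available as a Lean formalization; see \cite[Theorem 2.16 and Remark 2.17]{BP}. All these works use the additive structure of an interval, through equidistribution in residue classes, Poisson summation, or the fact that a linear form in the coefficients takes only $O(H)$ values.

Pham and Xu \cite{PX} asked how much the distribution matters. Building on an idea of Rivin \cite{Ri}, they showed that if the coefficients are drawn from arbitrary sets of $N$ integers and $a_0\ne0$, then $f$ is reducible with probability $O(\E[\tau(a_0)]/N)$, where $\tau$ is the divisor function. Van der Waerden's conjecture was their motivation, and they explain in \cite[Section 3]{PX} why their method does not reach the Galois group.

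\subsection{Main Result}

We prove both forms of van der Waerden's conjecture for arbitrary coefficient sets of polynomial height, in every sufficiently large degree. We begin with two statements about uniform distributions on sets.

\begin{theorem}\label{thm:sets}
Let $d\ge10^6$ and $B\ge1$. Let $A_0,\dots,A_{d-1}$ be any sets of $N$ integers in $[-N^B,N^B]$, and let the $a_i$ be independent and uniform in $A_i$. Then
\[
\P(G_f\ne S_d)=O_{d,B}(1/N).
\]
Moreover, for every positive integer $K$ with $d\ge10^{4K+2}$,
\[
\P(f\text{ is irreducible and }G_f\ne S_d)=O_{d,B}(N^{-K}).
\]
\end{theorem}

The first bound is optimal, as one sees by taking $0\in A_0$. The sets may consist of primes, of polynomial values, or of integers with missing digits, and they may lie in a single residue class to a modulus far larger than $N$.

The next theorem holds in all degrees and needs only two random coefficients. Up to a factor $N^\ee$, it extends Gallagher's bound to arbitrary sets.

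\begin{theorem}\label{thm:two}
Let $d\ge2$, $H\ge3$ and $\ee>0$. Fix integers $a_2,\dots,a_{d-1}\in[-H,H]$, and let $a_0,a_1$ be independent and uniform in any two sets of $N$ integers in $[-H,H]$. Then
\[
\P(G_f\ne S_d)=O_{d,\ee}\big(N^{-1/2+\ee}\log H\big).
\]
\end{theorem}

Thus $G_f=S_d$ with high probability as soon as $N\ge(\log H)^{2+\ee}$ and $N\to\infty$, with no assumption on the divisors of $a_0$.

Theorem~\ref{thm:sets} is a special case of a result for nonuniform distributions of much larger height.

\begin{definition}
Let $N\in\mathbb N$ and $H\ge3$. A random integer $a$ is \emph{$(N,H)$-spread} if $|a|\le H$ always and $\P(a=n)\le1/N$ for every $n$.
\end{definition}

\begin{theorem}\label{thm:spread}
Let $K$ be a positive integer and $d\ge10^{4K+2}$. Let $a_0,\dots,a_{d-1}$ be independent and $(N,H)$-spread, where $H\le\exp(N^{1/d})$.
\begin{enumerate}
\item With probability $1-O_d(N^{-K})$, either $G_f=S_d$ or $f$ has an irreducible factor over $\Q$ of degree at most $10^{2K+3}$.
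\item We have
\[
\P(G_f\ne S_d)=O_d\left(\frac1N+\frac{\E[\tau(a_0)I(a_0\ne0)]}{N^{4/3}}\right).
\]
\end{enumerate}
\end{theorem}

For example, binomial coefficients $a_i\sim B(n,1/2)$ give $\P(G_f\ne S_d)=O_d(n^{-1/2})$. Part (1) also tolerates dependence: if the joint law is at most $N^J$ times a product law as in the theorem, then (1) holds with error $O_d(N^{J-K})$.

None of these theorems uses any form of the Bombieri--Lang conjecture. For intervals and large $d$, our saving $K\asymp\log d$ exceeds the bounded saving of \cite{ACD}, but is much smaller than that of \cite{BP}. The threshold $10^6$ has not been optimized, and our method does not give the sharp bound in small degrees. Remark~\ref{rem:mordell} shows that the theorem of Alp\"oge et al.\ lowers the threshold for the first bound in Theorem~\ref{thm:sets} to $11$.

\subsection{Strategy}

To exclude a subgroup $G$, we choose a class function $\phi$ on $S_d$ that equals $1$ on $G$, and evaluate it on the factorization type of $f$ modulo many primes. This is the principle behind \cite{Ga73} and the square sieve \cite{HB}. The counting argument of the larger sieve \cite{Ga71} shows that an arbitrary set of $N$ integers is well spread modulo most primes below $N$. To save $N^{-K}$, however, we must control $4K$ primes at once. Their product is far larger than $N$, so the coefficients cannot be equidistributed modulo it.

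We get around this by giving each prime but one its own block of coefficients, and conditioning on that block modulo that prime. The box inequality of Babai, Nisan and Szegedy \cite{BNS} then removes all these primes together. This replaces the $q$-analogue of van der Corput differencing used in \cite{HBP,ACD}, and it needs no additive structure.

What remains is a correlation of many shifts of $\phi$ over $\F_p[x]$, in which we must save a large power of $p$. For the M\"obius function, Carmon and Rudnick \cite{CR} saved $p^{1/2}$, and \cite{ACD} saves a power linear in $d$ for two shifts, by a topological $h$-principle. We need any number of shifts, and every character of $S_d$ whose Young diagram has many boxes below the first row. We obtain this from Artin's vanishing theorem and a local computation.

Factors of small degree are invisible to these characters. For them we enumerate the divisors of $a_0$ as in \cite{Ri,PX}, and then use the incidence theorems of \cite{SZ,RSZ} in place of the Schwartz--Zippel lemma.

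\subsection{Organization of the Paper}

Section~\ref{sec:criterion} proves the general criterion, Theorem~\ref{thm:criterion}. Its correlation hypothesis is checked in Section~\ref{sec:check}. Section~\ref{sec:small} treats factors of small degree. The theorems above are proved in Section~\ref{sec:models}.

\subsection{Notation}

Both $X=O(Y)$ and $X\ll Y$ mean $|X|\le CY$. The constant may depend on $d$, $\ee$ and the class function under discussion, but not on $N$, $H$, the distributions or the primes. We may always assume that $N$ is large. We write $[n]=\{1,\dots,n\}$ and $I(\cdot)$ for an indicator. The irreducible character of $S_d$ attached to a partition $\lambda$ is $\chi_\lambda$, and its \emph{depth} is $d-\lambda_1$.

The extreme points of the polytope of $(N,H)$-spread laws are the uniform laws on sets of $N$ integers in $[-H,H]$. All our bounds are preserved under mixtures. So in the proofs, each random coefficient $a_i$ is uniform in a set $A_i\subset[-H,H]$ of exactly $N$ integers.

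\section{A general criterion for excluding a Galois group}\label{sec:criterion}

Let $\mathcal M_p$ be the set of monic polynomials of degree $d$ in $\F_p[x]$, and let $\phi$ be a real class function on $S_d$. For squarefree $F\in\mathcal M_p$, let $\phi_p(F)$ be the value of $\phi$ on a permutation whose cycle lengths are the degrees of the irreducible factors of $F$. Put $\phi_p(F)=0$ if $F$ is not squarefree. We apply $\phi_p$ to integral polynomials by reducing them modulo $p$.

\begin{definition}
The class function $\phi$ is \emph{$(m,r)$-uncorrelated} if
\[
\sum_{F\in\mathcal M_p}\phi_p(F+h_1)\cdots\phi_p(F+h_m)\ll p^{d-r/2}
\]
uniformly over all primes $p$ and all distinct $h_1,\dots,h_m\in\F_p[x]$ of degree less than $d$.
\end{definition}

\begin{theorem}\label{thm:criterion}
Let $K$ be a positive integer, put
\[
s=4K-1,\qquad n=11K2^s,\qquad b=sn,
\]
and let $d\ge3b$. Let $G\le S_d$, and suppose that some $(2^{s+1},4b)$-uncorrelated class function $\phi$ equals $1$ on $G$. If $a_0,\dots,a_{d-1}$ are independent and $(N,H)$-spread with $H\le\exp(N^{1/d})$, then
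\[
\P(f\text{ is separable and }G_f\text{ is conjugate to a subgroup of }G)\ll N^{-K}.
\]
\end{theorem}

We need two lemmas. The first is the standard box inequality \cite{BNS}.

\begin{lemma}\label{lem:box}
Let $X_1,\dots,X_s$ be independent random variables with finite ranges. Let $\Phi,u_1,\dots,u_s$ be real functions of them, where $|u_j|\le1$ and $u_j$ does not depend on $X_j$. If $X_j^0,X_j^1$ are independent copies of $X_j$, then
\[
\big|\E[\Phi u_1\cdots u_s]\big|^{2^s}\le\E\prod_{\omega\in\{0,1\}^s}\Phi(X_1^{\omega_1},\dots,X_s^{\omega_s}).
\]
\end{lemma}

\begin{proof}
Apply the Cauchy--Schwarz inequality $s$ times, keeping the expectation over $X_j$ inside the square at step $j$. That step removes every copy of $u_j$ and doubles $X_j$.
\end{proof}

\begin{lemma}\label{lem:coset}
In the setting of Theorem~\ref{thm:criterion}, let $V\subset\F_p[x]$ be the span of $x^b,\dots,x^{d-1}$. Let $h_1,\dots,h_{2^s}\in\F_p[x]$ be distinct and of degree less than $d$. Then the average of $\Psi(F)=\prod_i\phi_p(F+h_i)$ over $F\in x^d+V$ is $O(p^{-b/2})$.
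\end{lemma}

\begin{proof}
Adding the squares of the sums over the other cosets of $V$ gives
\[
\Big|\sum_{F\in x^d+V}\Psi(F)\Big|^2\le\sum_{v\in V}\sum_{F\in\mathcal M_p}\Psi(F)\Psi(F+v)\ll p^{d-b}p^{d-2b}+p^d,
\]
because the $2^{s+1}$ shifts $h_i$ and $h_i+v$ are distinct for all but $O(1)$ values of $v$. Divide by $p^{2(d-b)}$ and use $d\ge3b$.
\end{proof}

We also use the following consequence of Chebyshev's estimate, valid for $P\ge2$:
\begin{equation}\label{eq:few}
\begin{gathered}
\text{a nonzero integer of size $H^{O(1)}$ is divisible by}\\
\text{a proportion $O(\log H/P)$ of the primes in $(P,2P]$.}
\end{gathered}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
\emph{Step 1: the primes.} Put $P=N^{4/5}$. Two independent copies of $a_i$ are equal with probability $1/N$. By \eqref{eq:few}, the probability that they are congruent modulo $p$ is therefore $O(\log H/P)$ on average over the primes $p\in(P,2P]$. By Markov's inequality there is a set $\cP$, containing at least half of these primes, such that
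\begin{equation}\label{eq:collision}
\sum_{c\bmod p}\P(a_i\equiv c\bmod p)^2\ll\frac{\log H}{p}\qquad(p\in\cP,\ 0\le i<d).
\end{equation}

On the event in the theorem, Dedekind's theorem gives $\phi_p(f)=1$ for all $p\nmid\disc f$. By \eqref{eq:few}, the average of $\phi_p(f)$ over $\cP$ is then at least $1/2$. Taking the moment of order $s+1=4K$, it suffices to prove
\begin{equation}\label{eq:moment}
\frac1{|\cP|^{s+1}}\sum_{p_0,\dots,p_s\in\cP}\big|\E[\phi_{p_0}(f)\cdots\phi_{p_s}(f)]\big|\ll N^{-K}.
\end{equation}

\emph{Step 2: discarding bad tuples.} For $q\in\cP$, a \emph{$q$-pair from $A_i$} is a random pair $(a,a')$, where $a$ is uniform in $A_i$ and $a'$ is uniform in $A_i\cap(a+q\Z)$. The probability that $a=a'$ is $1/N$ times the number of classes modulo $q$ that meet $A_i$, so it is at most $2N^{-1/5}$.

Say that $q$ \emph{obstructs} $p$ if, for some $i$, a $q$-pair from $A_i$ is congruent modulo $p$ with probability greater than $3N^{-1/5}$. In that case $\P(a\ne a',\ p\mid a-a')>N^{-1/5}$. By \eqref{eq:few} and Markov's inequality, each $q$ obstructs a proportion
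\[
O(N^{1/5}\log H/P)=O(N^{-1/2})
\]
of $\cP$.

Call $(p_0,\dots,p_s)$ \emph{bad} if every entry is obstructed by some other entry. Then there is a map $\sigma$ from $\{0,\dots,s\}$ to itself, without fixed points, such that $p_{\sigma(j)}$ obstructs $p_j$ for all $j$. Such a map has at most $2K$ cycles. Choose freely the prime at one index on each cycle. There are at least $2K$ other indices, and they can be filled in an order in which $\sigma(j)$ precedes $j$. Hence the bad tuples have proportion $O((N^{-1/2})^{2K})=O(N^{-K})$, and may be ignored in \eqref{eq:moment}.

\emph{Step 3: removing all primes but one.} After reordering, we may suppose that none of $p_1,\dots,p_s$ obstructs $p=p_0$. Write $f=Z+X_1+\dots+X_s$, where
\[
X_j=\sum_{(j-1)n\le i<jn}a_ix^i,\qquad Z=x^d+\sum_{b\le i<d}a_ix^i.
\]
Condition on $Z$ and, for every $j\in[s]$, on $X_j\bmod p_j$. The $X_j$ remain independent, and $\phi_{p_j}(f)$ no longer depends on $X_j$. Lemma~\ref{lem:box}, followed by Jensen's inequality to undo the conditioning, gives
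\begin{equation}\label{eq:theta}
\big|\E[\phi_{p_0}(f)\cdots\phi_{p_s}(f)]\big|^{2^s}\ll\E\,\Theta(Z),\qquad
\Theta(z)=\E\prod_{\omega\in\{0,1\}^s}\phi_p\Big(z+\sum_{j=1}^sX_j^{\omega_j}\Big).
\end{equation}
Here the coefficients of $x^i$ in $(X_j^0,X_j^1)$ form a $p_j$-pair from $A_i$, independently for different $i$. The function $\Theta$ is defined on $x^d+V$, and $0\le\Theta\ll1$ by Lemma~\ref{lem:box}.

Since $p_j$ does not obstruct $p$, we have $\P(X_j^0\equiv X_j^1\bmod p)\le(3N^{-1/5})^n$. If none of these $s$ congruences holds, then the $2^s$ shifts in \eqref{eq:theta} are distinct modulo $p$, because different blocks involve different monomials. By Lemma~\ref{lem:coset}, the average of $\Theta$ over $x^d+V$ is therefore $O(N^{-n/5}+p^{-b/2})=O(N^{-n/5})$. The same bound holds for the average of $\Theta^2$. The Cauchy--Schwarz inequality and \eqref{eq:collision} now give
\[
\E\,\Theta(Z)\ll(\log H)^{d/2}N^{-n/10}\le N^{1/2-n/10}\le N^{-K2^s}.
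\]
With \eqref{eq:theta}, this proves \eqref{eq:moment}.
\end{proof}

\section{Checking the correlation condition}\label{sec:check}

\begin{theorem}\label{thm:check}
Let $m,r$ be positive integers and $d\ge50mr$. Every real linear combination of irreducible characters of $S_d$ of depth at least $12r$ is $(m,r)$-uncorrelated.
\end{theorem}

\subsection{Two cohomological lemmas}

The first lemma is the usual passage from $\C$ to finite fields.

\begin{lemma}\label{lem:transfer}
Let $\pi:\mathcal X\to T$ be a separated morphism of schemes of finite type over $\Z[1/2]$. Let $\cL$ be the local system attached to a finite \'etale Galois cover of $\mathcal X$ and a rational representation of its group, with character $\chi$. Suppose that $\HH^\nu_c(\mathcal X_t(\C),\cL)=0$ for all $\nu>\nu_0$ and all $t\in T(\C)$. Then
\[
\sum_{y\in\mathcal X_t(\F_p)}\chi(\mathrm{Frob}_y)\ll p^{\nu_0/2}
\]
uniformly over odd primes $p$ and $t\in T(\F_p)$.
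\end{lemma}

\begin{proof}
Regard $\cL$ as a $\Q_2$-sheaf. The sheaves $R^\nu\pi_!\cL$ are constructible and their formation commutes with base change. In particular their stalks have bounded dimension. For $\nu>\nu_0$, the comparison theorem shows that their supports miss $T_\Q$. These supports are constructible, so they lie over finitely many primes. For all other primes, apply the Grothendieck trace formula and Deligne's theorem \cite{De} that the eigenvalues of Frobenius on $\HH_c^\nu$ have modulus at most $p^{\nu/2}$.
\end{proof}

The second lemma says that each independent direction with monodromy $-1$ kills one more degree of local cohomology.

\begin{lemma}\label{lem:local}
Let $E,D_1,\dots,D_r$ be germs of hypersurfaces at a point $w$ of a complex manifold, where $E$ may be empty. Let $\iota$ be the inclusion of the complement of their union, and let $\cL$ be a local system of $\Q$-vector spaces on this complement. Suppose that for each $j\in[r]$:
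\begin{enumerate}
\item there is a holomorphic vector field $\xi_j$ tangent to $E$ and to every $D_k$ with $k\ne j$;
\item $D_j$ is a finite union of smooth hypersurfaces through $w$, each transverse to $\xi_j$, and any two of them meet only inside $E$;
\item the monodromy of $\cL$ around one of these hypersurfaces is the scalar $-1$.
\end{enumerate}
Then $(R^\nu\iota_*\cL)_w=0$ for $\nu<r$.
\end{lemma}

\begin{proof}
We use induction on $r$, the case $r=0$ being empty. Choose coordinates $(z_1,z')$ centred at $w$ with $\xi_1=\partial/\partial z_1$. Take a small disc $\Delta$ in $z_1$, and then a much smaller ball $B'$ in $z'$. On $\Delta\times B'$ we have $E=\Delta\times E'$ and $D_k=\Delta\times D_k'$ for $k\ge2$. The components of $D_1$ are graphs of functions $B'\to\frac12\Delta$, and they are disjoint over $B'\setminus E'$. So over $B'\setminus E'$, the projection $\pi$ from $(\Delta\times B')\setminus D_1$ is a locally trivial fibration by punctured discs.

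On a fibre, $\cL$ has no $\HH^0$ by (3), and no cohomology above degree $1$. Thus $R\pi_*\cL=\cL'[-1]$ for a local system $\cL'$ on the complement of $E'\cup D_2'\cup\dots\cup D_r'$.

We check the hypotheses for $\cL'$. The field $\xi_k-(\xi_kz_1)\,\partial/\partial z_1$, restricted to $z_1=0$, satisfies (1) and (2). Let $\zeta(z')=0$ be an equation of the component of $D_k$ in (3), and let $\mathcal S$ be the rank one local system of $\sqrt\zeta$. Over a neighbourhood of a general point of $\{\zeta=0\}$ in $B'$, the local system $\cL\otimes\mathcal S$ extends across $\zeta=0$, and $\pi$ is still locally trivial. Hence $\cL'\otimes\mathcal S$ extends as well, which gives (3).

By induction, for each fixed $\Delta$ the cohomology of $\cL$ in degrees below $r$ vanishes in the direct limit over $B'$. Now let $\Delta$ shrink.
\end{proof}

\subsection{The vanishing argument}

\begin{proof}[Proof of Theorem~\ref{thm:check}]
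Expand each factor $\phi$ into irreducible characters, and translate $F$ so that $h_1=0$. Let $\rho_1,\dots,\rho_m$ be the rational representations in one term of the expansion. We only use that $\rho_1$ has depth at least $12r$.

Take distinct $h_1=0,h_2,\dots,h_m\in\C[x]$ of degree less than $d$. Let $U\subset\C^d$ be the space of monic $f$ of degree $d$ for which every $f+h_i$ is squarefree. The roots of $f+h_i$ and the representation $\rho_i$ define a local system $\cL_i$ on $U$. Put $\cL=\cL_1\otimes\dots\otimes\cL_m$. We will prove
\begin{equation}\label{eq:vanish}
\HH^\nu(U,\cL)=0\qquad(\nu<r).
\end{equation}
Since $\cL$ is self-dual, Poincar\'e duality then gives $\HH^\nu_c(U,\cL)=0$ for $\nu>2d-r$. The theorem follows from Lemma~\ref{lem:transfer}, with $T$ the scheme of such tuples $(h_i)$.

\medskip
\emph{Step 1: splitting off quadratic factors.} Put $R=6r$ and $e=d-2R$, so that $e\ge38mr$. The column group of the Young diagram of $\rho_1$ acts by its sign on some nonzero vector of $\rho_1$. A column of height $c$ provides $\lfloor c/2\rfloor\ge(c-1)/2$ disjoint transpositions, so there are at least $R$ in total. By Frobenius reciprocity, $\rho_1$ is a summand of the representation induced from $\mathrm{sgn}\boxtimes\mathrm{reg}$ on $S_2^R\times S_e$, where $\mathrm{reg}$ is the regular representation of $S_e$.

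The corresponding cover $\widetilde U\to U$ parametrizes factorizations
\[
f=g_1\cdots g_R\,Q,\qquad g_j=(x-\alpha_j)^2-u_j,\qquad Q\text{ monic of degree }e.
\]
Let $\widetilde\cL$ be the tensor product on $\widetilde U$ of the local systems of $\sqrt{u_1},\dots,\sqrt{u_R}$, the local system defined by $\mathrm{reg}$ and the roots of $Q$, and the pullbacks of $\cL_2,\dots,\cL_m$. By the projection formula, $\HH^\nu(U,\cL)$ is a summand of $\HH^\nu(\widetilde U,\widetilde\cL)$.

\medskip
\emph{Step 2: discarding degenerate parameters.} Let $Y=\C^{d-R}$ be the space of tuples $y=(\alpha_1,\dots,\alpha_R,Q)$. Call $j\in[R]$ \emph{special} for $y$ if $\alpha_j$ is a root of $Q$, or a root of some $h_i-h_{i'}$ with $i\ne i'$, or equal to $\alpha_k$ for some $k\ne j$. For a polynomial or binary form $F$, let $\kappa(F)$ be the sum of the multiplicities of its multiple roots.

The $y$ with at least $2r$ special indices form a set of codimension at least $r$. A monic polynomial of degree $d$ with $\kappa\ge14r$ has at most $d-7r$ distinct roots, so such polynomials form a set of dimension at most $d-7r=\dim Y-r$. Also, the map $(y,u)\mapsto f$ is finite. Hence there is a Zariski open set $Y'\subset Y$, with complement of codimension at least $r$, such that each $y\in Y'$ has fewer than $2r$ special indices and satisfies
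\begin{equation}\label{eq:kappa}
\kappa(f+h_i)\le14r\qquad\text{for all }u\in\C^R\text{ and all }i.
\end{equation}
Let $U'$ be the part of $\widetilde U$ over $Y'$. Removing a closed set of codimension at least $r$ from a smooth variety does not change the cohomology of a local system in degrees up to $2r-2$. So it suffices to show that $\HH^\nu(U',\widetilde\cL)=0$ for $\nu<r$.

\medskip
\emph{Step 3: reduction to a local statement.} Let $X=Y'\times(\mathbf P^1)^R$, where each $u_j$ may now be infinite. Let $\iota:U'\to X$ be the inclusion and put $\cK=R\iota_*\widetilde\cL$. For $y\in Y'$ and $J\subset[R]$, let $X_{y,J}$ be the set of points over $y$ at which $u_j=0$ exactly for $j\in J$. This is an affine space of dimension $R-|J|$, with coordinates $1/u_j$ for $j\notin J$. It is enough to prove
\begin{equation}\label{eq:strata}
\HH_c^\nu(X_{y,J},\cK)=0\qquad(\nu<r).
\end{equation}
Indeed, these sets stratify the compact fibre over $y$, so $\cK$ then has no cohomology below degree $r$ on any fibre. Proper base change and the Leray spectral sequence give the same for $\HH^\nu(X,\cK)=\HH^\nu(U',\widetilde\cL)$.

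Suppose that $|J|\le5r$. We use three standard facts \cite[\S4.1]{BBD}. The complex $\cK$ lies in perverse degrees $\ge d$. Restriction to a hypersurface lowers such a bound by at most one. On an affine variety, a complex in perverse degrees $\ge c$ has $\HH_c^\nu=0$ for $\nu<c$, by Artin's theorem. Since $X_{y,J}$ is locally cut out by $d-(R-|J|)$ equations, we get vanishing for $\nu<R-|J|$, and $R-|J|\ge r$.

For $|J|>5r$, we prove \eqref{eq:strata} by showing that the stalk of $\cK$ at each $w\in X_{y,J}$ vanishes in degrees below $r$. For this we verify the hypotheses of Lemma~\ref{lem:local}.

\medskip
\emph{Step 4: the boundary near $w$.} For each $k$ with $u_k=\infty$ at $w$, use $1/u_k$ as a coordinate and replace $g_k$ by $g_k/u_k$. Let $t$ be the product of these coordinates, with $t=1$ if there are none. Near $w$,
\[
F=g_1\cdots g_RQ=tf,\qquad F_i=F+th_i
\]
are holomorphic families of nonzero binary forms of degree $d$. The complement of $U'$ is the zero set of $t\prod_i\disc F_i$.

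We claim that $\kappa(F_i)\le38r$ at $w$. If $t(w)\ne0$ this follows from \eqref{eq:kappa}. If $t(w)=0$, then $F_i=F$ at $w$. This form is $Q$ times a form of degree $12r$, so $\kappa(F)\le\kappa(Q)+24r$, and $\kappa(Q)\le14r$ by \eqref{eq:kappa} with $i=1$.

Fewer than $2r$ indices are special, and the $g_k$ with $k\notin J$ have fewer than $2r$ roots in total. We can therefore choose a set $J_0\subset J$ of $r$ indices $j$ that are not special and for which $\alpha_j$ is not among those roots. For $j\in J_0$, the point $\beta_j=\alpha_j(w)$ is a root of $F$ at $w$ of multiplicity exactly $2$.

For each $i$ and each multiple root $\beta\in\mathbf P^1$ of $F_i$ at $w$, let $W_{i,\beta}$ be the Weierstrass factor of $F_i$ at $\beta$. This is the factor whose roots are the roots of $F_i$ near $\beta$, normalized to be monic in a fixed affine coordinate around $\beta$. It varies holomorphically near $w$, and $\disc F_i$ is a unit times $\prod_\beta\disc W_{i,\beta}$. For $j\in J_0$, let $D_j$ be the union over $i$ of the hypersurfaces $\disc W_{i,\beta_j}=0$. Let $E$ be the union of $\{t=0\}$ and all the remaining hypersurfaces $\disc W_{i,\beta}=0$.

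If $t(w)\ne0$, then only $i=1$ contributes to $D_j$, since $h_i(\beta_j)\ne0$ for $i\ge2$. If $t(w)=0$, then every $i$ contributes. In both cases the root is exactly double. So the $i$th part of $D_j$ is $\{c_i=0\}$, where $c_i$ is the value of $F_i$ at its unique critical point near $\beta_j$. Under a perturbation of a polynomial, the derivative of a nondegenerate critical value is the value of the perturbation at the critical point. When $t(w)=0$, it follows that $c_i-c_{i'}$ is $t$ times a holomorphic function whose value at $w$ is $(h_i-h_{i'})(\beta_j)\ne0$. Thus the parts of $D_j$ meet only inside $E$.

\medskip
\emph{Step 5: the vector fields.} Fix $j\in J_0$, and let $W$ be the product of all $W_{i,\beta}$ with $\beta\ne\beta_j$. Then $\deg W\le38mr\le e$, and $W$ is coprime to $g_j$ at $w$. The ideal $(g_j,W)$ therefore contains all binary forms of degree $e+1$. A holomorphic family of surjective linear maps has a local holomorphic right inverse. Hence, with $z$ denoting the homogenizing variable, there is a holomorphic family of forms $Q_1$ of degree $e-1$ such that
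\[
W\mid g_jQ_1-zQ.
\]
Define $\xi_j$ by $\xi_ju_j=1$ and $\xi_jQ=zQ_1$, keeping all other coordinates fixed. The factor $z$ ensures that $Q$ stays monic. Then $\xi_jt=0$, and for every $i$,
\begin{equation}\label{eq:xi}
\xi_jF_i=\xi_jF=z\,(g_jQ_1-zQ)\prod_{k\ne j}g_k.
\end{equation}

Let $\beta\ne\beta_j$. By \eqref{eq:xi}, $W_{i,\beta}$ divides $\xi_jF_i$. It is coprime to its cofactor in $F_i$, so it divides $\xi_jW_{i,\beta}$. As it is monic, $\xi_jW_{i,\beta}=0$. Thus $\xi_j$ is tangent to $E$ and to every $D_k$ with $k\ne j$. On the other hand, \eqref{eq:xi} shows that at $w$,
\[
\xi_jc_i=-(F/g_j)(\beta_j)\ne0.
\]
So the parts of $D_j$ are smooth and transverse to $\xi_j$.

Finally, the part with $i=1$ is $\{u_j=0\}$. It is not contained in $E$ or in another $D_k$, since these are tangent to $\xi_j$. At a general point of it, therefore, $t\ne0$, the double root of $g_j$ is the only multiple root of $f$, and the other $f+h_i$ are squarefree. The only tensor factor of $\widetilde\cL$ that ramifies there is $\sqrt{u_j}$, so the monodromy is $-1$. Lemma~\ref{lem:local} now gives \eqref{eq:strata}, and hence \eqref{eq:vanish}.
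\end{proof}

\section{Factors of small degree}\label{sec:small}

In this section $a_0\ne0$ is fixed, and $a_1,\dots,a_{d-1}$ are independent and uniform in sets of $N$ integers. Their size plays no role. We use the following standard form of the Schwartz--Zippel lemma.

\begin{lemma}\label{lem:grid}
A subvariety of $\C^n$ of dimension $e$ and bounded degree contains $O(N^e)$ points of a product of $n$ sets of size $N$.
\end{lemma}

\begin{proof}
On an irreducible component of positive dimension, some coordinate is nonconstant. Slice by its $N$ possible values, and use B\'ezout's theorem and induction on $e$.
\end{proof}

\subsection{Linear factors}

Sharir and Zahl \cite[Theorem 1.3]{SZ} bound incidences with curves from a family of given dimension. For the five-dimensional family of graphs of real polynomials of degree at most $4$, their theorem says that $m$ points and $n$ distinct graphs have
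\begin{equation}\label{eq:incidence}
O_\ee\big(m^{10/21}n^{19/21+\ee}+m^{2/3}n^{2/3}+m+n\big)
\end{equation}
incidences.

\begin{lemma}\label{lem:roots}
Let $d\ge11$. For every finite set $\Lambda\subset\R\setminus\{0\}$,
\[
\sum_{\alpha\in\Lambda}\P(f(\alpha)=0)\ll\frac1N+\frac{|\Lambda|}{N^2}.
\]
\end{lemma}

\begin{proof}
For independent $X,X'$ and a constant $c$, we have
\[
2\P(X+X'=c)\le\sum_y\P(X=y)^2+\sum_y\P(X'=y)^2.
\]
Apply this to the contributions of $a_1,\dots,a_5$ and of $a_6,\dots,a_{10}$ to $f(\alpha)$, after conditioning on the other coefficients. Dividing by powers of $\alpha$, it suffices to bound $\sum_{\alpha\in\Lambda}\sum_y\pi(\alpha,y)^2$. Here $\pi(\alpha,y)=\P(Q(\alpha)=y)$, and $Q$ has degree at most $4$, with five independent coefficients uniform in sets of size $N$. Note that $\pi\le1/N$.

Let $C$ be a large constant integer. The pairs with $\pi\le C/N^2$ contribute at most $C|\Lambda|/N^2$. For a power of two $1\le M\le N/C$, let $\mathcal S_M$ be the set of pairs $(\alpha,y)$ with $\alpha\in\Lambda$ and $1/(2MN)<\pi\le1/(MN)$, and put $E_M=\sum_{\mathcal S_M}\pi$. These pairs contribute at most $E_M/(MN)$. So it suffices to show that $E_M\ll M^{19/20}$.

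Put $L=CM$. Cut each of the five coefficient sets into $T=\lfloor N/L\rfloor$ runs of consecutive elements, each with between $L$ and $2L$ elements. This divides the polynomials $Q$ into $T^5$ boxes. Fix $(\alpha,y)$. After reversing the order of some coordinates, $Q(\alpha)$ is strictly increasing in each coefficient. So the equation $Q(\alpha)=y$ has solutions in at most one box on each line of boxes in the direction $(1,1,1,1,1)$, and hence in at most $5T^4$ boxes.

We have $|\mathcal S_M|\le2MNE_M$. On average over the boxes, the graphs in a box therefore pass through $O(LME_M)$ points of $\mathcal S_M$, and they have $N^5E_M/T^5\ge L^5E_M$ incidences with those points. Apply \eqref{eq:incidence} in each box with $n\le(2L)^5$ and $\ee=1/250$, and average using concavity in $m$. After division by $L^5$, this gives
\[
E_M\ll(ME_M)^{10/21}L^{1/50}+\frac{(ME_M)^{2/3}}L+\frac{ME_M}{L^4}+1
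\]
with an absolute constant. For large $C$ the third term is absorbed by the left side. It follows that $E_M\ll M^{10/11+21/550}\le M^{19/20}$.
\end{proof}

\subsection{Factors of degree at least two}

We use the theorem of Raz, Sharir and de Zeeuw \cite[Theorem 1.1]{RSZ}. Let $\Phi\in\C[x_1,\dots,x_4]$ be irreducible and of bounded degree, with no partial derivative identically zero. Then one of the following holds:
\begin{enumerate}
\item[(i)] $\Phi$ has $O(N^{8/3})$ zeros on every product of four sets of size $N$;
\item[(ii)] near each point outside a two-dimensional subvariety, the zero set of $\Phi$ is given by $\psi_1(x_1)+\dots+\psi_4(x_4)=0$, where the $\psi_i$ are injective analytic functions.
\end{enumerate}

\begin{lemma}\label{lem:factors}
Let $k\ge2$, $d\ge3k+1$ and $b_0\ne0$. The probability that $f$ has a monic factor in $\C[x]$ of degree $k$ with constant term $b_0$ is $O(N^{-4/3})$, uniformly in $a_0$ and $b_0$.
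\end{lemma}

\begin{proof}
Let $S\subset\C^{d-1}$ be the set of $(a_1,\dots,a_{d-1})$ for which there is such a factor. It is the image, under a finite map, of the affine space of monic pairs $(g,h)$ of degrees $k$ and $d-k$ with $g(0)=b_0$ and $h(0)=a_0/b_0$. Hence $S$ is an irreducible hypersurface. Its degree is bounded, since it is cut out by the polynomial $\prod(b_0-(-1)^k\alpha_{i_1}\cdots\alpha_{i_k})$ of \cite{PX}, the product being over all choices of $k$ roots of $f$. Let $\Phi$ be its irreducible equation.

With subscripts denoting derivatives in $a_1,\dots,a_4$, put
\[
J(\Phi)=\det\begin{pmatrix}0&\Phi_3&\Phi_4\\ \Phi_1&\Phi_{13}&\Phi_{14}\\ \Phi_2&\Phi_{23}&\Phi_{24}\end{pmatrix}.
\]
On $\Phi=0$ we have $J(u\Phi)=u^3J(\Phi)$. So the vanishing of $J$ at a smooth point of a hypersurface does not depend on the local equation. Also, $J$ vanishes for an equation as in (ii), and for a function that does not involve one of the four variables.

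We claim that $J(\Phi)$ is not identically zero on $S$. Consider $f=gh$, where the roots $\alpha_1,\dots,\alpha_k$ of $g$ are simple roots of $f$. Near $f$, a branch of $S$ is a level set of $\Psi=\sum_j\log\alpha_j$. With $c_j=-1/f'(\alpha_j)$ we have $\Psi_i=\sum_jc_j\alpha_j^{i-1}$. Expanding the determinant gives $J(\Psi)=-\partial_U\partial_V\Psi$ for the fixed directions
\[
U=\Psi_2x-\Psi_1x^2,\qquad V=\Psi_4x^3-\Psi_3x^4,
\]
whose coefficients are evaluated at $f$. Implicit differentiation gives
\[
\partial_U\alpha_j=-\frac U{f'}(\alpha_j),\qquad
\partial_U\partial_V\alpha_j=\Big(-\frac{f''UV}{f'^3}+\frac{(UV)'}{f'^2}\Big)(\alpha_j).
\]
So when all $\alpha_j$, all $c_j$, and $f''(\alpha_2),\dots,f''(\alpha_k)$ are fixed, $J(\Psi)$ is an affine function of $f''(\alpha_1)$. Its slope is a nonzero multiple of
\[
U(\alpha_1)V(\alpha_1)=\alpha_1^4\Big(\sum_jc_j(\alpha_j-\alpha_1)\Big)\Big(\sum_jc_j\alpha_j^2(\alpha_j-\alpha_1)\Big).
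\]
Fix $g$ with distinct roots. As $k\ge2$, we can choose nonzero $c_j$ for which this slope is nonzero. Since $\deg h\ge2k+1$, Hermite interpolation lets us prescribe $h(0)$ and all $h(\alpha_j)$ and $h'(\alpha_j)$, and hence all $f'(\alpha_j)$ and $f''(\alpha_j)$. Thus $J(\Psi)\ne0$ for some $f$. The same then holds at nearby smooth points of $S$ on this branch, which proves the claim.

By Lemma~\ref{lem:grid}, the set $S\cap\{J(\Phi)=0\}$ has probability $O(N^{-2})$. For the other points, fix $a_5,\dots,a_{d-1}$. A point with $J(\Phi)\ne0$ is a smooth point of the resulting hypersurface in $\C^4$. The component through it involves all four variables and does not satisfy (ii), so it satisfies (i). There are $O(1)$ components, and together they have probability $O(N^{8/3-4})$.
\end{proof}

\section{Models of random polynomials}\label{sec:models}

\subsection{All coefficients random}

To apply Theorem~\ref{thm:criterion}, we need a class function for each subgroup.

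\begin{lemma}\label{lem:group}
Let $k\ge1$ and $d\ge\max(8k,50)$. Let $G$ be a proper subgroup of $S_d$ whose orbits all have more than $k$ elements. Then some real linear combination of irreducible characters of depth greater than $k$ equals $1$ on $G$.
\end{lemma}

\begin{proof}
If $G$ is the alternating group, take the sign character. Otherwise, we first show that for every partition $\mu$ with $0\le|\mu|\le k$ there is a permutation $\sigma_\mu$, lying in no conjugate of $G$, whose cycles of length at most $k$ have type exactly $\mu$.

If $G$ is intransitive, its orbits have fewer than $d-k$ elements, and we take the cycle type $(\mu,d-|\mu|)$. If $G$ is transitive, choose a prime $\ell$ with $d/2<\ell<3d/4$, which exists by \cite{Na}. Take the cycle type $(\mu,\ell,d-\ell-|\mu|)$, noting that $d-\ell-|\mu|>k$. A power of this permutation is an $\ell$-cycle. A transitive group containing such a cycle is primitive, and so contains the alternating group by Jordan's theorem \cite[Theorem 3.3E]{DM}. Thus $\sigma_\mu$ lies in no conjugate of $G$.

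Let $\mathcal V$ be the real span of the irreducible characters of depth at most $k$. Let $c_\eta(\sigma)$ be the number of $\sigma$-invariant subsets on which $\sigma$ has cycle type $\eta$. By Young's rule, $\mathcal V$ is spanned by the permutation characters of the Young subgroups with a part of size at least $d-k$. So $\mathcal V$ lies in the span of the $c_\eta$ with $|\eta|\le k$. The matrix $(c_\eta(\sigma_\mu))$ is unitriangular with respect to inclusion of multisets. Hence no nonzero element of $\mathcal V$ vanishes at all the $\sigma_\mu$.

By duality, there is a class function $\psi$ supported on the classes of the $\sigma_\mu$ such that $\langle\psi,v\rangle=\langle1,v\rangle$ for all $v\in\mathcal V$. Then $1-\psi$ is orthogonal to $\mathcal V$ and equals $1$ on $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spread}]
Take $s,b$ as in Theorem~\ref{thm:criterion}, and put $m=2^{s+1}$, $r=4b$ and $k=10^{2K+3}$. Then
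\[
50mr=4400Ks4^s\le10^{4K+2}\le d,\qquad 12r=528Ks2^s\le k\le d/10.
\]
Indeed, for $K=1$ the two left sides are $844800$ and $12672$, and increasing $K$ by one multiplies them by less than $10^4$ and $10^2$ respectively.

Suppose that $G_f\ne S_d$ and that $f$ has no irreducible factor of degree at most $k$. If $f$ is inseparable, then it has fewer than $d-k$ distinct roots. This has probability $O(N^{-k})$ by Lemma~\ref{lem:grid}. If $f$ is separable, then $G_f$ is one of the $O(1)$ groups covered by Lemma~\ref{lem:group}. The class function given by that lemma is $(m,r)$-uncorrelated by Theorem~\ref{thm:check}. Theorem~\ref{thm:criterion} now proves (1).

For (2), use (1) with $K=1$. It remains to bound the probability of a factor of degree at most $10^5$. We have $\P(a_0=0)\le1/N$. Given $a_0\ne0$, a monic rational factor of $f$ is integral, and its constant term is one of the $2\tau(a_0)$ signed divisors of $a_0$. Lemmas~\ref{lem:roots} and~\ref{lem:factors} bound the conditional probability by $O(1/N+\tau(a_0)N^{-4/3})$. Now average over $a_0$.
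\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sets}]
For $N$ large in terms of $d$ and $B$ we have $N^B\le\exp(N^{1/d})$. Also $\tau(a_0)\ll_BN^{1/3}$ when $0<|a_0|\le N^B$. Both claims now follow from Theorem~\ref{thm:spread}.
\end{proof}

\begin{remark}\label{rem:mordell}
The uniform Bombieri--Lang theorem, as stated in \cite[Theorem 2.16]{BP}, bounds the number of rational points on a curve of genus $g\ge2$ in terms of $g$. If one grants it, the first bound in Theorem~\ref{thm:sets} holds for every $d\ge11$, as follows.

With probability $1-O(1/N)$, the polynomial $f-a_0$ has $d-1$ distinct critical values. The $a_0$-line then has a geometrically connected $S_d$-cover whose branch cycles are $d-1$ transpositions and a $d$-cycle. Let $g$ be the genus of its quotient by a proper subgroup $G$ of index $M$. If $G$ is transitive, it contains at most half of the transpositions, and the Riemann--Hurwitz formula gives $2g-2\ge M(d-9)/4$. If $G=S_k\times S_{d-k}$ with $2\le k\le d-2$, the transpositions contribute at least $2M(d-2)/d$ to the ramification and the $d$-cycle at least $M/2$, so $2g-2\ge M(1/2-4/d)$. In both cases $g\ge2$. Hence only $O(1)$ values of $a_0$ give $G_f\ne S_d$ without a rational root, and Lemma~\ref{lem:roots} handles the rational roots. This argument saves a single factor of $N$, so it does not give the second bound in Theorem~\ref{thm:sets} for $K\ge2$.
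\end{remark}

\subsection{Two random coefficients}

Now let $d\ge2$ be arbitrary, and write $f=g(x)+a_1x+a_0$ with $g$ fixed. Here we use only two primes, together with a nearly optimal bound for a bilinear form.

\begin{lemma}\label{lem:norm}
Let $\phi$ be a real class function on $S_d$ with mean zero. The $p\times p$ matrix $M_p(u,v)=\phi_p(g+vx+u)$ has operator norm $O(p^{1/2+\ee})$, uniformly in $g$.
\end{lemma}

\begin{proof}
We may assume that $\phi$ is the character of a nontrivial irreducible representation $\rho$. We show that for each fixed $\ell$, the entries of $(M_pM_p^{\mathsf T})^\ell$ are $O_\ell(p^\ell)$. Taking the trace then gives $\|M_p\|^{2\ell}\ll_\ell p^{\ell+1}$, which suffices.

Work over $\C$. The curve $D=\{\disc(g+vx+u)=0\}$ is parametrized by
\[
\beta\mapsto(u,v)=(\beta g'(\beta)-g(\beta),\,-g'(\beta)),
\]
and neither coordinate is constant. The parametrization is birational, since $du/dv=-\beta$. So all but finitely many points of $D$ give a polynomial with one double root and no other multiple root. On all but finitely many horizontal and vertical lines, the cover defined by the roots is therefore connected and has transpositions as its local monodromies at the points of $D$. Its monodromy group is then $S_d$.

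Let $\mathcal N$ be the local system of $\rho$ on $\C^2\setminus D$, extended by zero. For a constructible complex $\mathcal F$ on the $u$-line, define a complex on the $v$-line by
\[
T\mathcal F=R\,\mathrm{pr}_{v!}(\mathrm{pr}_u^*\mathcal F\otimes\mathcal N).
\]
Define $T'$ in the same way with $u$ and $v$ exchanged.

If $\mathcal F$ is a sheaf, then $T\mathcal F$ lies in degrees at most $2$, and we claim that its cohomology sheaf in degree $2$ has finite support. Indeed, for all but finitely many $v$, the sheaf $\mathcal F$ is locally constant near every $u$ with $(u,v)\in D$. The loops around these points, and their conjugates, act trivially on $\mathcal F$ and generate $S_d$ in their action on $\mathcal N$. So $\mathcal F\otimes\mathcal N$ has no coinvariants on that line, and its $\HH^2_c$ vanishes. If $\mathcal F$ has finite support, then $T\mathcal F$ is a sheaf in degree $0$. The same statements hold for $T'$.

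Say that a complex has \emph{level at most $\nu$} if its cohomology sheaves vanish above degree $\nu+1$ and have finite support in degree $\nu+1$. By the preceding paragraph, $T$ and $T'$ raise the level by at most one. A skyscraper sheaf $\delta_u$ has level at most $-1$. Hence the stalks of $(T'T)^\ell\delta_u$ vanish above degree $2\ell$.

By base change, the stalk at $u'$ is the compactly supported cohomology of $\C^{2\ell-1}$ with coefficients in a tensor product of $2\ell$ pullbacks of $\mathcal N$. The corresponding sum over $\F_p^{2\ell-1}$ is the $(u,u')$ entry of $(M_pM_p^{\mathsf T})^\ell$. Lemma~\ref{lem:transfer}, with parameters $(g,u,u')$, completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
We may assume that $\log H\le N^{1/2}$. The discriminant is a nonzero polynomial in $a_0$, so $f$ is inseparable with probability $O(1/N)$.

Fix a proper subgroup $G<S_d$. The set $\mathcal C$ of permutations lying in no conjugate of $G$ is nonempty. So $\phi(\sigma)=1-(d!/|\mathcal C|)\,I(\sigma\in\mathcal C)$ has mean zero and equals $1$ on $G$. Put $P=N^{1/2}\log H\le N$, and let $\cP$ be the set of primes in $(P,2P]$. By \eqref{eq:few} and Dedekind's theorem, the probability that $f$ is separable with $G_f$ conjugate to $G$ is at most
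\[
\frac4{|\cP|^2}\sum_{p,q\in\cP}\E[\phi_p(f)\phi_q(f)].
\]
The terms with $p=q$ contribute $O(\log P/P)=O(N^{-1/2+\ee})$.

For $p\ne q$, the expectation is the bilinear form with matrix $M_p\otimes M_q$, evaluated at the laws of $a_0$ and $a_1$ modulo $pq$. By Lemma~\ref{lem:norm} it is $O(P^{1+\ee}(\gamma_0+\gamma_1))$, where $\gamma_i$ is the probability that two independent copies of $a_i$ are congruent modulo $pq$. By \eqref{eq:few}, the average of $\gamma_i$ over $p\ne q$ is $O(1/N+(\log H/P)^2)=O(1/N)$. These terms therefore contribute $O(P^{1+\ee}/N)=O(N^{-1/2+\ee}\log H)$. Summing over $G$ finishes the proof.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{ACD} T.~C. Anderson, S. Chow, R. Dietmann, D. Hokken, P. Koymans, R.~J. Lemke Oliver, W. Sawin and M. Shusterman, \emph{The strong form of Van der Waerden's conjecture via twisted Chowla}, arXiv:2608.22297.

\bibitem{BNS} L. Babai, N. Nisan and M. Szegedy, \emph{Multiparty protocols, pseudorandom generators for logspace, and time-space trade-offs}, J. Comput. System Sci. \textbf{45} (1992), 204--232.

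\bibitem{BKK} L. Bary-Soroker, D. Koukoulopoulos and G. Kozma, \emph{Irreducibility of random polynomials: general measures}, Invent. Math. \textbf{233} (2023), 1041--1120.

\bibitem{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem{BP} O. Ben-Porath, \emph{Enumerative Galois theory via uniform Bombieri--Lang}, arXiv:2612.46628.

\bibitem{Bh} M. Bhargava, \emph{Galois groups of random integer polynomials and van der Waerden's conjecture}, Ann. of Math. (2) \textbf{201} (2025), 339--377.

\bibitem{BV} E. Breuillard and P.~P. Varj\'u, \emph{Irreducibility of random polynomials of large degree}, Acta Math. \textbf{223} (2019), 195--249.

\bibitem{CR} D. Carmon and Z. Rudnick, \emph{The autocorrelation of the M\"obius function and Chowla's conjecture for the rational function field}, Q. J. Math. \textbf{65} (2014), 53--61.

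\bibitem{CD} S. Chow and R. Dietmann, \emph{Enumerative Galois theory for cubics and quartics}, Adv. Math. \textbf{372} (2020), 107282.

\bibitem{Co} S.~D. Cohen, \emph{The distribution of Galois groups and Hilbert's irreducibility theorem}, Proc. London Math. Soc. (3) \textbf{43} (1981), 227--250.

\bibitem{De} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem{DM} J.~D. Dixon and B. Mortimer, \emph{Permutation Groups}, Springer, 1996.

\bibitem{Ga71} P.~X. Gallagher, \emph{A larger sieve}, Acta Arith. \textbf{18} (1971), 77--81.

\bibitem{Ga73} P.~X. Gallagher, \emph{The large sieve and probabilistic Galois theory}, Proc. Sympos. Pure Math. \textbf{24} (1973), 91--101.

\bibitem{HB} D.~R. Heath-Brown, \emph{The square sieve and consecutive square-free numbers}, Math. Ann. \textbf{266} (1984), 251--259.

\bibitem{HBP} D.~R. Heath-Brown and L.~B. Pierce, \emph{Counting rational points on smooth cyclic covers}, J. Number Theory \textbf{132} (2012), 1741--1757.

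\bibitem{Na} J. Nagura, \emph{On the interval containing at least one prime number}, Proc. Japan Acad. \textbf{28} (1952), 177--181.

\bibitem{OD} E.~M. O'Dorney, \emph{Galois groups of integer polynomials with prescribed coefficients}, arXiv:2609.31597.

\bibitem{PX} H.~T. Pham and M.~W. Xu, \emph{Irreducibility of random polynomials of bounded degree}, Discrete Anal. 2021:7.

\bibitem{RSZ} O.~E. Raz, M. Sharir and F. de Zeeuw, \emph{The Elekes--Szab\'o theorem in four dimensions}, Israel J. Math. \textbf{227} (2018), 663--690.

\bibitem{Ri} I. Rivin, \emph{Galois groups of generic polynomials}, arXiv:1511.06446.

\bibitem{SZ} M. Sharir and J. Zahl, \emph{Cutting algebraic curves into pseudo-segments and applications}, J. Combin. Theory Ser. A \textbf{150} (2017), 1--35.

\bibitem{vdW} B.~L. van der Waerden, \emph{Die Seltenheit der reduziblen Gleichungen und der Gleichungen mit Affekt}, Monatsh. Math. Phys. \textbf{43} (1936), 133--147.

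\end{thebibliography}

\end{document}
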